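\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\bI}{\mathbf I}
\newcommand{\bJ}{\mathbf J}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fm}{\mathfrak m}
\newcommand{\trdeg}{\operatorname{trdeg}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\ini}{\operatorname{in}}

\begin{document}
\title{Places of bounded transcendence defect admit local uniformization
in almost all characteristics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
Let $P$ be a $K$-trivial place of an algebraic function field $F|K$ of
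characteristic $p>0$. Let $\delta$ be its transcendence defect, so that
$\delta=0$ means that $P$ is an Abhyankar place. We prove that $P$ admits
local uniformization, with monomialization of finitely many given
elements, if $p>12\,\delta\,20^\delta$. This bound does not depend on the
transcendence degree of $F|K$. The field $F$ is not extended, and nothing
is assumed about $K$, the residue field or the value group. We also prove
an arithmetic version over regular local rings.
\end{abstract}

\section{Introduction and main results}

Local uniformization in characteristic $0$ is due to Zariski [Z]. In
positive and mixed characteristic it is known in dimension at most three,
by the work of Abhyankar [A] and of Cossart and Piltant [CP]. For function
fields of any dimension it holds after a finite extension, which can be
taken separable [KK2] or purely inseparable [T].

Knaf and Kuhlmann [KK] showed that no extension is needed for Abhyankar
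places with separable residue field extension. Cutkosky [C] removed the
separability hypothesis, and Teissier [Te] treated Abhyankar valuations of
excellent equicharacteristic local domains with algebraically closed
residue field. The purpose of this paper is to go beyond Abhyankar places
while keeping both features of these results: the dimension is arbitrary,
and the function field is not extended.

We use the notation of [KK]. A place $P$ of a function field $F|K$ has
valuation $v_P$, valuation ring $\cO_P$, value group $v_PF$ and residue
field $FP$. Its \textbf{transcendence defect} is the non-negative integer
\[
\trdeg F|K-\trdeg FP|KP-\dim_\Q\bigl((v_PF/v_PK)\otimes\Q\bigr).
\]
Let $R\subseteq\cO_P$ be a ring with field of fractions $K$, and let
$Z\subset\cO_P\setminus\{0\}$ be finite. A \textbf{local model} of $F$ is
the localization, at the center of $P$, of a finitely generated
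$R$-subalgebra of $\cO_P$ with field of fractions $F$. We call $(P,Z)$
\textbf{$R$-uniformizable with monomialization} if some regular local model
$B$ has a regular parameter system such that each element of $Z$ is a unit
of $B$ times a monomial in these parameters.

\begin{theorem}\label{MT}
Let $P$ be a $K$-trivial place of transcendence defect $\delta$ of a
function field $F|K$ of characteristic $p$. Assume that
\begin{equation}\label{bound}
p>12\,\delta\,20^{\delta}.
\end{equation}
Then for every finite set $Z\subset\cO_P\setminus\{0\}$ the pair $(P,Z)$ is
$K$-uniformizable with monomialization, on a local model of dimension
$\dim_\Q(v_PF\otimes\Q)+\delta$. If $FP|K$ is separable, this model is
smooth over $K$.
\end{theorem}

For $\delta=0$ condition (\ref{bound}) is empty, and the statement is
[KK, Theorem~1.1] together with [C]. For each $\delta\geq1$ the theorem
excludes only finitely many primes, the same ones in all dimensions. A
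non-trivial place has $\delta<\trdeg F|K$, so we obtain:

\begin{corollary}
If $\trdeg F|K=d$ and $p>12(d-1)20^{d-1}$, then every $K$-trivial place of
$F|K$ admits local uniformization with monomialization.
\end{corollary}

The same proof applies in mixed characteristic.

\begin{theorem}\label{MT2}
Let $R$ be a regular local ring of characteristic $0$ and residue
characteristic $p>0$, with field of fractions $K$. Let $P$ be a place of
transcendence defect $\delta_0$ of a function field $F|K$, dominating $R$.
Assume that $P$ has rank one or that $\dim R=1$. If (\ref{bound}) holds for
$\delta=\max(1,\delta_0+\dim R-1)$, then every pair $(P,Z)$ is
$R$-uniformizable with monomialization.
\end{theorem}

Unlike [KK, Theorem~1.2], this requires neither that $P$ be an Abhyankar
place, nor that $(K,P)$ be defectless, $FP|KP$ separable, $v_PF/v_PK$
torsion-free or $\dim R\leq2$. The price is the bound on $p$ and the
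condition on the rank.

One expects local uniformization to hold without (\ref{bound}). We do not
prove this, and the method needs some bound of this kind. We have not tried
to optimize the constants.

We reduce the order of a hypersurface by weighted transformations along
$P$. Weighted blowing up resolves singularities in characteristic $0$
([ATW], [Mc]); there the weights are chosen lexicographically. In
characteristic $p$, invariants of that kind can get worse [Mo]. We instead
choose the weights $u_1\geq\dots\geq u_n$ so as to minimize a linear form
$\sum\alpha_iu_i$, where $\alpha_i$ is roughly $5^{-i}$. This is in the
spirit of Kempf's theory of instability [Ke]. The core of the paper is
Theorem~\ref{key}, which implies that this minimum cannot decrease, even at
a point with inseparable residue field. The bound on $p$ is used only there
and in Lemma~\ref{sorted}.

Several ingredients adapt known ideas. Lemma~\ref{margin} is modelled on
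the comparison of $F$-purity with log discrepancies [HW].
Lemma~\ref{discs} is a variant of a lemma of Ax [Ax], and formula
(\ref{KN}) is the non-archimedean Kempf--Ness theorem [Bu] for binary
forms. The finiteness argument in Proposition~\ref{order} follows
Hironaka's preparation of characteristic polyhedra [H2]. The passage to
higher rank follows Novacoski and Spivakovsky [NS]; see also [T2].

\section{Monomial valuations and the Cartier operator}

Let $k$ be a field of characteristic $p$ and $Y=(Y_1,\dots,Y_n)$. For
$u\in\R^n$ we write $|u|=\sum u_i$, and $u^\downarrow$ for the decreasing
rearrangement of $u$. The word decreasing allows equalities. We use two
kinds of $k$-trivial valuations $\nu$ of $k(Y)$.
\begin{itemize}
\item[(W)] Take a maximal ideal $\fp$ of $k[Y]$, polynomials
$z_1,\dots,z_n$ which are regular parameters at $\fp$, and
$u\in\R_{>0}^n$. For $f\in k[Y]_\fp$ let $\nu f\geq\lambda$ mean that $f$
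lies in the ideal generated by the $z^\beta$ with
$\beta\cdot u\geq\lambda$. We call $\nu$ a \textbf{weighting} at $\fp$.
\item[(T)] Take $z_i\in Y_i+k(Y_{i+1},\dots,Y_n)$ and $u\in\R^n$, and put
$\nu(\sum c_\beta z^\beta)=\min\{\beta\cdot u\mid c_\beta\ne0\}$.
\end{itemize}
In both cases $u$ is the \textbf{type} of $\nu$. If $z'$ is another regular
parameter system in (W) and $\nu z_i'\geq u_i$ for all $i$, then $z'$ and
$u$ define the same weighting, as one sees by comparing colengths.

Extend $\nu$ to an algebraic closure. As $\nu$ has no transcendence defect,
the maximum
\[
g_i=\max\{\nu(Y_i-h)\mid h\text{ algebraic over }k(Y_{i+1},\dots,Y_n)\}
\]
exists. If $h$ attains it, then $\nu$ is a Gauss valuation in $Y_i-h$. In
case (T) we have $g=u$.

For the rest of this section let $k$ be finitely generated over
$\mathbb F_p$, with $p$-basis $\pi$. The letter $q$ denotes powers of $p$,
and $o(1)$, $O(1)$ refer to $q\to\infty$. A $p$-basis $z$ of $k(Y)$ has
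Hasse derivatives $\partial^{[\gamma]}$ and a logarithmic Taylor map
$f\mapsto\sum z^\gamma\partial^{[\gamma]}(f)\Delta^\gamma$, the ring
homomorphism with $z_j\mapsto z_j(1+\Delta_j)$. For the $p$-basis $(\pi,Y)$
we write this map as $f\mapsto\sum\partial_\gamma(f)\Delta^\gamma$. The
Cartier operator $\kappa_q$ is defined by
\[
\kappa_q\Bigl(\sum_{0\leq\gamma_j<q}f_\gamma^q\,(\pi,Y)^\gamma\Bigr)
=f_{(q-1,\dots,q-1)}.
\]
We denote the corresponding operator of $k(Y_i,\dots,Y_n)$ by
$\kappa_q^{(i)}$.

\begin{lemma}\label{loss}
Let $\nu$ be of kind (W) or (T) and of type $u$. Put $D=|u|-\sum\nu Y_i$.
\begin{itemize}
\item[a)] $D\geq0$, and $\nu(\partial_\gamma f)\geq\nu f-2D|\gamma|$.
\item[b)] Uniformly in $f\in k(Y_i,\dots,Y_n)$,
\[
\nu(\kappa_q^{(i)}f)\geq\nu f/q-(|u|-g_1-\dots-g_{i-1})-o(1).
\]
\item[c)] In case (W),
$g_1+\dots+g_j\leq u_1^\downarrow+\dots+u_j^\downarrow$ for all $j$.
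\end{itemize}
\end{lemma}

\begin{proof}
Extend $z$ to a $p$-basis. In case (T) use $\pi$, and in case (W) use lifts
of a $p$-basis of the residue field at $\fp$. In the expansion
$f=\sum f_\gamma^qz^\gamma$, the value of $f$ is the least value of a
summand. Hence the operators $z^\gamma\partial^{[\gamma]}$ do not decrease
values. The Jacobian $J$ of $(\pi,Y)$ with respect to $z$ has value $0$.

a) The Taylor map of $z$ multiplies the members of $(\pi,Y)$ by series
$1+G_j(\Delta)$ with coefficients of value $\geq0$. The determinant $d$ of
the linear part of $G$ has value $D$. By Newton's lemma,
$G^{-1}(d^2\Delta)$ has coefficients of value $\geq0$. We obtain the Taylor
map of $(\pi,Y)$ from that of $z$ by substituting $G^{-1}$, and a) follows.

For b) and c) let $\varphi_i=\partial_{Y_i}^{[q-1]}$. We first find
$f_i\in k(Y_i,\dots,Y_n)$ with
\begin{equation}\label{fi}
\varphi_i(f_i)=1,\qquad\nu f_i\geq qg_i-O(1).
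\end{equation}
Let $h$ attain $g_i$ and let $m(Y_i)$ be its minimal polynomial. The
leading form of $m$ in $Y_i-h$ has some degree $e\geq1$. Write $q-1=Ne+j$
with $0\leq j<e$. The coefficient of $(Y_i-h)^{q-1}$ in $m^N(Y_i-h)^j$ has
value $N\nu m-Neg_i$. So for some $j'\leq j$ the element
$\varphi_i(m^NY_i^{j'})$ has value at most $N\nu m-qg_i+O(1)$. It lies in
$k(Y_i^q,Y_{i+1},\dots,Y_n)$, over which $\varphi_i$ is linear. Dividing
$m^NY_i^{j'}$ by it gives $f_i$.

b) The Cartier operator on top differential forms does not depend on the
$p$-basis. Thus $\kappa_q(f)=\kappa_q^z(fJ)/J$, where $\kappa_q^z$ is
formed with $z$. This proves b) for $i=1$. In general use
$\kappa_q^{(i)}(f)=\kappa_q(f_1\cdots f_{i-1}f)$ and (\ref{fi}).

c) The operator $\varphi_1\cdots\varphi_j$ on $k[Y]_\fp$ is linear over
$q$-th powers and has order at most $j(q-1)$. It is therefore a
$k[Y]_\fp$-linear combination of Hasse derivatives $\partial^{[\gamma]}$ of
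the $p$-basis $z$ with all $\gamma_l<q$ and $|\gamma|\leq j(q-1)$. So it
decreases values by at most $(q-1)(u_1^\downarrow+\dots+u_j^\downarrow)$.
It maps $f_1\cdots f_j$ to $1$. Now use (\ref{fi}) and let $q\to\infty$.
\end{proof}

\section{Semistable systems of polynomials}\label{semi}

Fix $\alpha,w\in\R^n_{>0}$ such that, for all $i$,
\begin{equation}\label{steep}
\alpha_i>4\sum_{l>i}\alpha_l,\qquad\alpha_iw_i>4\sum_{l>i}\alpha_lw_l .
\end{equation}
The second condition follows from the first if $w$ is decreasing, and it is
an open condition. Put
\[
\|u\|=\alpha\cdot u^\downarrow,\qquad H=5\cdot4^{n-1}|\alpha|/\alpha_n .
\]
The function $\|u\|$ is convex.

Give $Y_i$ the degree $w_i$. \textbf{Triangular coordinates} are
polynomials $Y_i+A_i(Y_{i+1},\dots,Y_n)$ with $\deg A_i\leq w_i$. Let $I$
be a finite set of polynomials of maximal degree $d$. We write $\bar f$ for
the part of degree $d$ of a polynomial $f$, and
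$\bar I=\{\bar f\mid f\in I\}$. Let $N(I)$ be the convex hull of the
exponents occurring in $\bar I$, and let $\nu I=\min_{f\in I}\nu f$.

A \textbf{system} is a formal finite product $\bI=\prod I_j^{c_j}$ with
real $c_j\geq0$. We put $N(\bI)=\sum c_jN(I_j)$ and
$\nu\bI=\sum c_j\nu I_j$. We call $\bI$ \textbf{semistable} for $\alpha$
and $w$ if $\alpha\in N(\bI)$ in all triangular coordinates. Note that only
finitely many polytopes occur in this condition.

\begin{theorem}\label{key}
Assume that $p>H$ and that $\bI$ is semistable. Let $\nu$ have type $u$.
Put $E=\|u\|-\nu\bI$ in case (W), and $E=\alpha\cdot u-\nu\bI$ in case (T).
Then there are triangular coordinates $Y$ such that $y=(\nu Y_i)_i$ and
$D=|u|-|y|$ have the following properties.
\begin{itemize}
\item[a)] $0\leq D\leq2HE/|\alpha|$. In particular, $E\geq0$.
\item[b)] If $Y^\beta$ occurs in a polynomial $f$ of total degree $d$, then
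$\beta\cdot y\geq\nu f-2dD$.
\item[c)] In case (W), $\alpha\cdot y\leq\|u\|$, and $y=u^\downarrow$ if
$E=0$.
\end{itemize}
If the polynomials in $\bI$ are homogeneous for certain weight vectors,
then the coordinates can be chosen homogeneous for them too.
\end{theorem}

The data are defined over a finitely generated subfield of $k$, over which
$\bI$ is still semistable. So we assume for the rest of this section that
$k$ is finitely generated. We shall eliminate the variables one at a time.
In the next three lemmas $I$ is a semistable finite set, $b=\alpha_1$ and
$\alpha'=(\alpha_2,\dots,\alpha_n)$. The maximal degree in $I$ is
$\alpha\cdot w$. By (\ref{steep}), the members of $I$ have degree less than
$5b/4$ in $Y_1$.

\begin{lemma}\label{margin}
Let $\nu$ be a $k$-trivial valuation and $y=(\nu Y_i)_i$. Suppose that
$\nu(\kappa_qf)\geq\nu f/q-A-o(1)$ uniformly in $f$, where $A\geq|y|$.
Suppose also that $\nu Y_1$ is maximal among triangular coordinates. Then
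\[
\nu I\leq\alpha\cdot y+\tfrac34\,b\,(A-|y|).
\]
If the members of $I$ are homogeneous for certain weight vectors, then
maximality among homogeneous coordinates suffices.
\end{lemma}

\begin{proof}
Let $\beta$ be a vertex of the Newton polytope of some $\bar f$, $f\in I$.
Put
\[
m=\max(\beta_1/2,\beta_2,\dots,\beta_n),\qquad N=\lfloor(q-1)/m\rfloor,
\]
and $\gamma=(2q-1,q-1,\dots,q-1)-N\beta$. The entries of $\gamma$ are
non-negative. Since $\beta$ is a vertex, $Y^{N\beta}$ occurs in $\bar f^N$.
So for suitable $c\in k$ the polynomial $\kappa_q(cf^NY^\gamma)$ has degree
$w_1$ and contains $Y_1$ with coefficient $1$. It is thus a triangular
coordinate, homogeneous if $f$ is. Therefore
\[
y_1\geq(N\nu f+\gamma\cdot y)/q-A-o(1).
\]
In the limit this reads $\nu f\leq\beta\cdot y+m(A-|y|)$. Now
$m\leq\beta_1/2+\beta_2+\dots+\beta_n$, and $\alpha$ is a convex
combination of such vertices $\beta$. Average and use (\ref{steep}).
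\end{proof}

Let $(L,v)$ be a complete algebraically closed valued field with value
group $\R$. A \textbf{disc} $x=(h,\rho)$ is a set $\{v(T-h)\geq\rho\}$ in
$L$. We write $x(f)$ for the Gauss value of $f\in L[T]$ on it. We put
$T=Y_1$. In the next two lemmas the $\partial_\gamma$ involve only $\pi$
and $Y_2,\dots,Y_n$.

\begin{lemma}\label{discs}
Equip $k_1=k(Y_2,\dots,Y_n)$ with the monomial valuation of type
$u'\in\R^{n-1}$ in some $w$-homogeneous triangular coordinates $z'$, and
let $L$ extend $k_1$. Then for every disc $x=(h,\rho)$ and every $\tau>0$,
\[
c:=\min_{f\in I,\,\gamma}\bigl(x(\partial_\gamma\bar f)+\tau|\gamma|\bigr)
-b\rho\ \leq\ \alpha'\cdot u'+\frac{b\tau}{4p}.
\]
\end{lemma}

\begin{proof}
For any disc put $\phi(h,\rho)=(h,\rho)(\bar I)-b\rho$. A disc $(a,\rho)$
with $a\in k_1$ defines a valuation of kind (T) and type $(\rho,u')$. Apply
Lemma~\ref{margin} to it and to $\bar I$, with the best choice of the first
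coordinate. Then $A-|y|=\rho-y_1\geq0$, and we obtain
\begin{equation}\label{rat}
\phi(a,\rho)\leq\alpha'\cdot u'\qquad(a\in k_1).
\end{equation}

We may assume that $c>\alpha'\cdot u'$. Consider the discs with
$\phi\geq c$. The disc $x$ is one of them, and by (\ref{rat}) none of them
contains $0$. If two of them are disjoint, then the smallest disc
containing both also has $\phi\geq c$. Indeed, each nonzero $\bar f$ has
fewer than $b$ roots in one of the two open subdiscs concerned, and its
contribution to $\phi$ increases as the disc on that side is enlarged.
Hence there is a largest disc $x_1=(h_1,\rho_1)$ with $\phi\geq c$. It
contains a root of some $\bar f$, so we may take $h_1$ algebraic over
$k_1$. By uniqueness, $x_1$ contains all conjugates of $h_1$ over the
completion $\hat k_1$.

Enlarge $L$ by variables $\Delta_j$ of value $\tau$, with the Gauss
valuation. The logarithmic Taylor map of the $p$-basis $(\pi,z')$ is then
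an isometric embedding $\sigma:k_1\to L$. Extend it to the algebraic
closure of $\hat k_1$. As in the proof of Lemma~\ref{loss}, we have
$\sigma\bar f=\sum\partial_\gamma(\bar f)G(\Delta)^\gamma$, where $G$ has
no constant term and has coefficients of value $\geq0$. So
$x(\sigma\bar I)-b\rho\geq c$. The largest disc with this property is
$(\sigma h_1,\rho_1)$. Both it and $x_1$ contain $x$, whence
$v(\sigma h_1-h_1)\geq\rho_1$.

Let $m$ be the minimal polynomial of $h_1$ over $\hat k_1$, of degree $e$.
Write $2q-1=Ne+j$ with $0\leq j<e$. Then
$\partial_T^{[q-1]}(m^NT^j)=T^q-\eta$ with $\eta\in\hat k_1$, and this
polynomial has value at least $q\rho_1-O(1)$ on $x_1$. Approximating
$\eta$, we find $\eta\in k_1$ such that $h_1^q-\eta$, and hence also
$\sigma\eta-\eta$, has value at least $q\rho_1-O(1)$.

Write $\eta=\sum\eta_\gamma^q(\pi,z')^\gamma$ with $0\leq\gamma_j<q$. For
$p^s<q$ the coefficient of $\Delta_j^{p^s}$ in $\sigma\eta$ is
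$\sum\binom{\gamma_j}{p^s}\eta_\gamma^q(\pi,z')^\gamma$. Its value is the
least value of a summand. For each $\gamma\neq0$ one of these binomial
coefficients is nonzero modulo $p$. It follows that
$v(\eta-\eta_0^q)\geq q\rho_1-q\tau/p-O(1)$, so that
\[
v(h_1-\eta_0)\geq\rho_1-\tau/p-o(1).
\]
Lowering $\rho_1$ by $\tau/p+o(1)$ thus gives a disc with center in $k_1$.
This lowers $\phi$ by at most $(b/4)(\tau/p+o(1))$, because the $\bar f$
have degree less than $5b/4$ in $T$. Now apply (\ref{rat}).
\end{proof}

\begin{lemma}\label{elim}
Assume that $\alpha$ is integral. There are a finite set
$I'\subset k[Y_2,\dots,Y_n]$ and an integer $N\geq1$ such that $I'$ is
semistable for $N\alpha'$ and has the following property. If $\nu$ is of
kind (W) or (T), $D\geq0$, and
$\nu(\partial_\gamma f)\geq\nu f-2D|\gamma|$ for all $f$ and $\gamma$, then
\[
\nu I'/N\geq\nu I-bg_1-\frac{bD}{2p}.
\]
If the members of $I$ are homogeneous for a weight vector, so are those of
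$I'$. For $n=1$, semistability means that $I'$ contains a nonzero constant.
\end{lemma}

\begin{proof}
Choose $\gamma_0$ such that the $\partial_\gamma f$ with $f\in I$ and
$|\gamma|\leq\gamma_0$ span the same $k$-space as all the
$\partial_\gamma f$. Regard them as a tuple of binary forms of degree $2b$
in the variable $T$.

Over an algebraically closed field, all $\mathrm{SL}_2$-invariants of
positive degree vanish on such a tuple if and only if its members have a
common zero of multiplicity greater than $b$ on the projective line. This
is the Hilbert--Mumford criterion [MFK]. Choose multihomogeneous invariants
$J_1,\dots,J_s$ over $k$, all of the same total degree $d$, which define
this locus. For every tuple $\Theta$ over $L$ we have
\begin{equation}\label{KN}
\min_jv(J_j(\Theta))/d=\sup_{x=(h,\rho)}\bigl(x(\Theta)-b\rho\bigr).
\end{equation}
Here ``$\geq$'' follows by moving $x$ to the unit disc. If the supremum is
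finite, it is attained. At a disc which attains it the reduced tuple has no
common zero of multiplicity greater than $b$, and equality follows.

From now on let $J_j\in k[Y_2,\dots,Y_n]$ denote the value of the invariant
on our tuple. Let $e_j$ be the sum of the orders $|\gamma|$, counted
according to the multidegree of $J_j$. Invariants are isobaric. Hence $J_j$
has degree at most $d(\alpha\cdot w-bw_1)$, and its part $\bar J_j$ of that
degree is its value on the $\partial_\gamma\bar f$. The claim on
homogeneity follows in the same way. By (\ref{KN}),
\begin{equation}\label{nuJ}
\nu J_j\geq d(\nu I-bg_1)-2De_j .
\end{equation}

Let $v$ be a valuation of type $u'$ as in Lemma~\ref{discs}. Multiply
$\partial_\gamma\bar f$ by a scalar of value $\tau|\gamma|$. That lemma and
(\ref{KN}) give
\[
\min_j(v\bar J_j+\tau e_j)\leq d\,\alpha'\cdot u'+\tau\,\frac{db}{4p}
\qquad\text{for all }\tau>0.
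\]
By separation in the plane, there are $\lambda_j\geq0$ with sum $1$ such
that $\sum\lambda_je_j\leq db/4p$ and
$\sum\lambda_jv\bar J_j\leq d\,\alpha'\cdot u'$. We may take $\lambda$ to
be a vertex of the rational polytope
\[
\Bigl\{\lambda_j\geq0,\ \sum\lambda_j=1,\ \sum\lambda_je_j\leq db/4p\Bigr\},
\]
which does not depend on $v$.

Let $N_0$ be a common denominator of the vertices of this polytope. Let
$I'$ consist of the corresponding products $\prod J_j^{N_0\lambda_j}$, and
put $N=N_0d$. Then $v\bar I'\leq N\alpha'\cdot u'$ for all $z'$ and $u'$,
which is semistability. The estimate follows from (\ref{nuJ}).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{key}]
Choose each $Y_i$ of maximal value among triangular coordinates, or among
the homogeneous ones. This is possible because $\nu$ takes only finitely
many values on a finite-dimensional $k$-space. Each term of a polynomial
$f$ of total degree $d$ is a $\Z$-linear combination of the
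$\partial_\gamma f$ with $|\gamma|\leq d$. So Lemma~\ref{loss}~a) gives b)
and $D\geq0$. Put
\[
E'=\alpha\cdot g+\alpha_n(|u|-|g|)-\nu\bI .
\]
By Lemma~\ref{loss}~c) and summation by parts, $E'\leq E$. We prove a) with
$E'$ in place of $E$.

Semistability is a rational polyhedral condition on $\alpha$ and the
exponents of $\bI$. By continuity and scaling we may assume that all of
these are integers, and then that $\bI$ is a finite set. Apply
Lemma~\ref{elim} $n$ times. We get semistable sets
$I_i\subset k[Y_i,\dots,Y_n]$ for vectors $N_i(\alpha_i,\dots,\alpha_n)$,
where $1\leq i\leq n+1$. Put
\[
E_i=\sum_{l\geq i}\alpha_lg_l-\frac{\nu I_i}{N_i},\quad
D_i=|u|-\sum_{l<i}g_l-\sum_{l\geq i}y_l,\quad
E''=E'+\frac{|\alpha|D}{2p}.
\]
Then $D=D_1\geq\dots\geq D_{n+1}\geq0$, and Lemma~\ref{elim} gives
$E_i\leq E''-\alpha_nD_{n+1}$. As $E_{n+1}=0$, we have $E''\geq0$.

Lemma~\ref{margin} and Lemma~\ref{loss}~b) yield
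$E_i\geq\alpha_i(D_i-D_{i+1})-\frac34\alpha_iD_i$, that is,
\[
D_i\leq4D_{i+1}+4E_i/\alpha_i .
\]
In particular $D_n\leq4E''/\alpha_n$, and then
\[
D\leq\sum_{i=1}^n\frac{4^iE''}{\alpha_i}\leq\frac{HE''}{|\alpha|}
=\frac{HE'}{|\alpha|}+\frac{H}{2p}\,D .
\]
Since $p>H$, this proves a).

In case (W) we have $\alpha\cdot y\leq\alpha\cdot g\leq\|u\|$. If $E=0$,
then $D=E'=0$. So $y=g$, and all inequalities in Lemma~\ref{loss}~c) are
equalities. This proves c).
\end{proof}

\section{Optimal weights}\label{opt}

From now on $\delta\geq1$, condition (\ref{bound}) holds, and
$n\leq\delta+1$. The infimum of $|\alpha|/\alpha_n$ under the first
condition in (\ref{steep}) is $5^{n-1}$. So we can fix such an $\alpha$
with $\Q$-linearly independent coordinates and $H<6\cdot20^{n-1}$. Then
\[
p>H\qquad\text{and}\qquad p>2(n-1)H .
\]
On a non-empty polyhedron in $\R^n_{\geq0}$ with rational normals, the form
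$\alpha\cdot u$ attains its minimum at exactly one point.

Let $k=\kappa(X_1,\dots,X_r)$ for a field $\kappa$. Suppose that
$\kappa[X^{\pm1},Y]$ is graded by a finitely generated torsion-free abelian
group, with $\kappa$ in degree $0$. We assume that all variables are
homogeneous and that the degrees of the $X_i$ are independent. We call the
homogeneous elements \textbf{graded} polynomials. A weighting is graded if
it is defined by graded parameters.

Let $\Omega=k(t_1,t_2,\dots)$ be purely transcendental over $k$. Consider
the group $\mathcal G$ of automorphisms of $\Omega[Y]$ generated by
$\operatorname{Aut}(\Omega|k)$ and by the following maps. They fix
$\kappa(t)$ and multiply each graded polynomial of degree $d$ by $\chi(d)$,
where $\chi$ is a homomorphism into $\kappa(t)^\times$. A polynomial over
$\Omega$ with one coefficient equal to $1$ is graded if $\mathcal G$
changes it only by scalar factors.

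For decreasing $w$, the \textbf{generic coordinates} are the linear forms
\[
Y_l+\sum_{j<l,\ w_j=w_l}t_{lj}Y_j ,
\]
where the $t_{lj}$ are distinct variables among the $t_i$. A system over
$k$ is \textbf{generically semistable} if it is semistable over $\Omega$ in
these coordinates.

\begin{lemma}\label{sorted}
Let $w$ be positive and decreasing. Let $\bI$ be generically semistable,
each of its sets being $w$-homogeneous of a single degree. Let $z$ be
$w$-homogeneous coordinates over $\Omega$ which are triangular with respect
to the generic ones. Let $\nu$ be the weighting given by $z$ and a vector
$u$ sufficiently close to $w$. If $\nu\bI=\alpha\cdot u$, then $u$ is
decreasing, and $\nu$ is the only weighting of type $u$ with this property.
\end{lemma}

\begin{proof}
We take $u$ so close to $w$ that $u$ and $2w-u$ satisfy (\ref{steep}), that
$u$ keeps the strict inequalities between the $w_l$, and that coordinates
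homogeneous for $u$ or $2w-u$ are $w$-homogeneous. Let $\bJ$ be the system
of the parts of least $\nu$-value of the sets in $\bI$. Its polytope is the
face of $N(\bI)$ on which $u$ is minimal. Hence $\bJ$ is semistable for $u$
and for $2w-u$.

Suppose that $\lambda=\max_l(u_{l+1}-u_l)>0$, attained at $l=i$. Then
$w_i=w_{i+1}$. After a birational change of the $t_{lj}$ we have
$\Omega=\Omega_0(t)$, with the following property. The generic coordinate
of index $i+1$ is a form over $\Omega_0$ plus $t$ times the one of index
$i$, and all the others are defined over $\Omega_0$.

Replace $t$ by $t+\Delta$ in $z_l$, and expand the result in terms
$\Delta^jz^\beta$. Let $\lambda'$ be the maximum of
$(u_l-\beta\cdot u)/j$ over all $l$ and all such terms with $j\geq1$. For
$l=i+1$ the term $\Delta z_i$ occurs with coefficient $1$, so
$\lambda'\geq\lambda$. Give $\Delta$ the weight $\lambda'$, and let
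$\sigma_\Delta z_l$ be the part of weight $u_l$ of the expansion.

Taking parts of least weight, we see that $\sigma$ is an $\Omega$-linear
action of the additive group on $\Omega[z]$. It fixes the polynomials in
$\bJ$, because $\bI$ does not involve $t$. It is non-trivial and preserves
$w$-degrees. The difference $\sigma_\Delta z_l-z_l$ involves only
$z_{l+1},\dots,z_n$, apart from the term $\Delta z_i$ for $l=i+1$ when
$\lambda'=\lambda$.

Apply Theorem~\ref{key} with degrees $u$ to $\bJ$ and the valuation
$\nu\circ\sigma_1$. It yields $u$-homogeneous triangular coordinates, which
we call $z$ again. The description of $\sigma$ remains valid, and
\[
D=\lambda'\sum_l\deg_\Delta\sigma_\Delta z_l>0 .
\]
If $\lambda'>\lambda$, then $\nu\circ\sigma_1$ is of kind (T) with $E=0$, a
contradiction. So $\lambda'=\lambda$. As a valuation of kind (W) it has
$E=\|u\|-\alpha\cdot u\leq(n-1)|\alpha|\lambda$. Therefore
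$\deg_\Delta\sigma_\Delta z_l\leq2(n-1)H<p$, and
\[
\sigma_\Delta z_l=\sum_{j<p}\Delta^j\xi^j(z_l)/j!
\]
for a derivation $\xi$ which lowers $u$-degrees by $\lambda$.

Let $Z_l$ be obtained from $\sigma_\Delta z_l$ by putting
$\Delta=-z_{i+1}/z_i$. Define $h_l=0$ for $l\leq i$, $h_{i+1}=-1$, and
$h_l=l-i$ for $l\geq i+2$. By (\ref{steep}), $\alpha\cdot h<0$. Let $\nu'$
be the valuation of kind (T) and type $u+h$ given by
$Z_1,\dots,Z_{i-1},z_i,\dots,z_n$.

The polynomials $\xi z_i$ and $\xi z_{i+1}-z_i$ involve only
$z_{i+2},\dots,z_n$. For $l\geq i+2$ the polynomial $\xi z_l$ involves only
$z_{l+1},\dots,z_n$. None of them has a constant term. So for $l\geq i$ all
monomials of $\xi^jz_l$ have $h$-degree at least $j$. The only exceptions
are $z_{i+1}$ itself and the term $z_i$ of $\xi z_{i+1}$, and their
contributions to $Z_{i+1}$ cancel. As $\nu'(z_{i+1}/z_i)=\lambda-1$, we get
$\nu'Z_l\geq u_l$ for all $l$.

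Each $f$ in $\bJ$ satisfies $f(z)=f(Z)$. Hence
$\nu'\bJ\geq\alpha\cdot u>\alpha\cdot(u+h)$, which contradicts
Theorem~\ref{key}~a). Thus $u$ is decreasing.

Now let $\nu'$ be any weighting of type $u$ with $\nu'\bI=\alpha\cdot u$.
For the degrees $2w-u$ on $\Omega[z]$, the top part of $\bI$ is $\bJ$.
Theorem~\ref{key}~c) gives $w$-homogeneous coordinates $Y$, triangular for
$2w-u$, with $\nu'Y_l=u_l$. They also satisfy $\nu Y_l\geq u_l$. So
$\nu'=\nu$.
\end{proof}

\begin{proposition}\label{generic}
Let $w\in\Q^n_{>0}$ be decreasing. Let $\bI$ be a system of graded
polynomials, of total $w$-degree $\alpha\cdot w$, each of its sets being
$w$-homogeneous of a single degree. Suppose that $\nu\bI\leq\alpha\cdot u$
whenever $\nu$ is a weighting in graded $w$-homogeneous coordinates whose
type $u$ is decreasing and close to $w$. Then $\bI$ is generically
semistable.
\end{proposition}

\begin{proof}
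Let $M$ be the set of monomials of degree $d$, a common multiple of the
$w_l$. Put $\bI_s=\bI^{1-s}M^{s\,\alpha\cdot w/d}$. In all coordinates
$N(\bI_1)$ is the simplex $\{\beta\geq0\mid\beta\cdot w=\alpha\cdot w\}$,
and $\alpha$ lies in its relative interior. Let $s\geq0$ be minimal such
that $\bI_s$ is generically semistable, and suppose that $s>0$.

Then in some coordinates $\alpha$ lies on the relative boundary of
$N(\bI_s)$. So there is a weighting $\nu$ as in Lemma~\ref{sorted} with
$\nu\bI_s=\alpha\cdot u$ and with $u$ not proportional to $w$. By that
lemma, $u$ is decreasing and $\nu$ is invariant under $\mathcal G$, where
we include $w$ in the grading.

The reduced Gr\"obner bases of the ideals $\{\nu\geq\lambda\}$ therefore
consist of graded $w$-homogeneous polynomials. Among them we can choose
coordinates which define $\nu$. Hence $\nu\bI\leq\alpha\cdot u$. But
$\nu\bI_1<\alpha\cdot u$, and so $\nu\bI_s<\alpha\cdot u$, a contradiction.
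\end{proof}

We must also allow the weight $0$. Let $\Phi$ be a graded polynomial and
$w\in\Q^n_{\geq0}$, and put $s=\alpha\cdot w$. We call $(\Phi,w)$ an
\textbf{optimal pair} of \textbf{level} $s$ if there are $w'\in\Q^n$ and
$\mu\geq0$ such that the following holds for all small irrational
$\theta>0$:
\begin{itemize}
\item $w(\theta)=w+\theta w'$ is positive and decreasing, and $\Phi$ is
$w(\theta)$-homogeneous of degree $1$;
\item $\{\Phi\}^s\Lambda^\mu$ is generically semistable for $w(\theta)$,
where $\Lambda$ is the set of variables $Y_l$ with $w_l(\theta)=\theta$. If
$\Lambda$ is empty, this factor is omitted.
\end{itemize}
For a non-empty set $S\subseteq\N^n\setminus\{0\}$ put
\[
\ell(S)=\min\{\alpha\cdot y\mid y\in\R^n_{\geq0},\
\beta\cdot y\geq1\text{ for all }\beta\in S\}.
\]
Let $S$ be the support of $\Phi$ in any $w(\theta)$-homogeneous coordinates
which are triangular with respect to the generic ones. Semistability shows:
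\begin{equation}\label{LP}
\ell(S)=s,\ \text{ and this minimum is attained only at }y=w .
\end{equation}

\begin{lemma}\label{acc}
There is no strictly increasing infinite sequence of numbers $\ell(S)$.
\end{lemma}

\begin{proof}
Given sets $S_j$, pass to a subsequence along which each $\beta$ eventually
lies in all or in none of them. Let $S$ be the limit set, and put
$\ell(\emptyset)=0$. By Dickson's lemma $S$ has finitely many minimal
elements, so $\ell(S_j)\geq\ell(S)$ for large $j$. Adding $1/N$ to all
entries of a vector which is optimal for $S$ shows that
$\ell(S_j)\leq\ell(S)+|\alpha|/N$ for large $j$. Hence $\ell(S_j)$
converges to $\ell(S)$ from above.
\end{proof}

\begin{proposition}\label{exist}
Let $\fp$ be a maximal ideal of $k[Y]$ generated by graded polynomials. Let
$0\ne\Psi\in\fp$ be graded, and let $\varepsilon>0$. Then there are a
graded weighting $\nu$ at $\fp$, of type $u$, with $\nu\Psi=1$, and a
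graded weighting $\nu_1$ at the origin of the polynomial ring $\gr_\nu$,
with the following property. In the parameters of $\nu_1$, the leading form
$\Phi=\ini_{\nu_1}\ini_\nu\Psi$ belongs to an optimal pair of level at
least $\|u\|-\varepsilon$.
\end{proposition}

\begin{proof}
Fix a small rational $\eta>0$ with $|\alpha|\eta\leq\varepsilon$. Consider
the graded weightings with $\nu\Psi\geq1$ and all $u_i\geq\eta$, and choose
one with $\|u\|$ minimal. Only monomials of total degree less than $1/\eta$
impose conditions. So the minimum exists and $u$ is rational. For small
$\eta$ we have $\nu\Psi=1$. Put $\Phi_1=\ini_\nu\Psi$, and include $u$ in
the grading of $\gr_\nu$.

Graded coordinates of $\gr_\nu$ lift to graded parameters which define
$\nu$. Suppose that in such coordinates $\Phi_1$ has $y$-order at least
$1$, where $y\in\R^n_{\geq0}$. Move $u$ slightly towards
$y+(\eta,\dots,\eta)$. By minimality and convexity,
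\begin{equation}\label{lower}
\|y\|\geq\|u\|-|\alpha|\eta .
\end{equation}

For small $\theta>0$, minimize $\alpha\cdot y$ over all ordered systems of
graded coordinates of $\gr_\nu$ and all $y_1\geq\dots\geq y_n\geq\theta$
for which $\Phi_1$ has $y$-order at least $1$. Only finitely many supports
occur. So one coordinate system attains the minimum for all small $\theta$,
at $w(\theta)=w+\theta w'$ with $w,w'$ rational. The minimum is
$s+\mu\theta$, where $s=\alpha\cdot w$ and $\mu=\alpha\cdot w'\geq0$. If
$w_n(\theta)>\theta$, then $\mu=0$. The leading form $\Phi$ of $\Phi_1$ for
$w(\theta)$ does not depend on $\theta$.

Fix a small rational $\theta$. Let $\nu'$ be a weighting in graded
$w(\theta)$-homogeneous coordinates, of decreasing type $y$ close to
$w(\theta)$. Then $\nu'\Phi_1=\nu'\Phi$. Minimality, applied to
$y/\nu'\Phi$, gives
\[
s\,\nu'\Phi+\mu y_n\leq\alpha\cdot y .
\]
By Proposition~\ref{generic}, the system $\{\Phi\}^s\Lambda^\mu$ is
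generically semistable for $w(\theta)$. The same then holds for irrational
$\theta$, since in that case homogeneity for $w(\theta)$ means homogeneity
for both $w$ and $w'$. Finally, (\ref{lower}) applies to $y=w$.
\end{proof}

For $w\in\Q^n_{\geq0}$, we call coordinates $Y^*$ \textbf{lowering} if each
$Y_i^*-Y_i$ is a sum of terms of $w$-degree less than $w_i$.

\begin{proposition}\label{rigid}
Let $(\Phi,w)$ be an optimal pair of level $s$. Let $\Psi$ be a graded
polynomial which is the sum of $\Phi$ and terms of $w$-degree less than
$1$. Let $\fp$ be a maximal ideal containing the variables of weight $0$.
Suppose that for each $\varepsilon>0$ there is a weighting at $\fp$ with
$\nu\Psi\geq1$ and $\|u\|\leq s+\varepsilon$. Then there is exactly one
system of lowering coordinates $Y^*$ with $\Psi=\Phi(Y^*)$. It is graded
and generates $\fp$.
\end{proposition}

\begin{proof}
We work over $\Omega$ in generic coordinates. Fix a very small irrational
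$\theta$. Then the top part of $\Psi$ for $w(\theta)$ is $\Phi$, and
triangular coordinates for $w(\theta)$ do not raise $w$-degrees.

Apply Theorem~\ref{key} to $\{\Psi\}^s\Lambda^\mu$ and the given
weightings. Then $E\leq\varepsilon$. In the resulting coordinates $Y'$ the
degree of $\Psi$ is bounded. So we may assume that its support is constant
along a sequence $\varepsilon\to0$, and that the vectors $y$ converge. By
parts b) and c) of the theorem, the limit satisfies $\alpha\cdot y\leq s$,
and $\beta\cdot y\geq1$ on the support of $\Psi$. By (\ref{LP}) the limit
is $w$.

Thus, for small $\varepsilon$, the polynomial $\Psi$ is $w$-homogeneous in
$Y'$, and the $Y_i'$ with $w_i>0$ vanish at $\fp$. Let $\Theta$ be the
automorphism formed by the top parts of the $Y_i'$ for $w$. Then
$Y^*=\Theta^{-1}(Y')$ is lowering, generates $\fp$ over $\Omega$, and
satisfies $\Psi=\Phi(Y^*)$.

For uniqueness over $\Omega$, suppose that $Y^*$ is lowering and
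$\Phi(Y^*)=\Phi(Y)$. Repeat the argument with $\Psi=\Phi$ and the
weightings of type $w(\theta')$ in $Y^*$, where $\theta'\to0$. This time
$Y'$ can be chosen $w$-homogeneous, so that $Y'=\Theta(Y)$. The values of
$Y_i'$ tend to $w_i$, and their degrees are bounded. So for small $\theta'$
they are $w$-homogeneous in $Y^*$ as well. Hence $\Theta(Y)=\Theta(Y^*)$,
and $Y^*=Y$.

By uniqueness, $\mathcal G$ changes the solution for $\Psi$, written in the
original coordinates, only by scalar factors. So it is graded.
\end{proof}

\section{Frames}

Let $R$ be a regular local ring of residue characteristic $p$, possibly a
field, with field of fractions $K$. Consider a function field over $K$ with
a valuation which dominates $R$ and takes values in $\Z\times\R$, ordered
lexicographically. We only use elements whose value has first component
$\geq0$. We write $vf$ for the second component if the first is $0$, and
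$vf=\infty$ otherwise. Since $R$ is universally catenary, the dimension of
a local model is determined by the transcendence degree of its residue
field.

A \textbf{frame} consists of a local model $(B,\fm,\kappa)$, elements
$x_1,\dots,x_r$ with finite and rationally independent values, elements
$y_1,\dots,y_n$, and real numbers $a_j\leq vy_j$. A monomial
$x^\gamma y^\beta$, with $\gamma\in\Z^r$ and $\beta\in\N^n$, has
\textbf{weight} $v(x^\gamma)+\beta\cdot a$. We require:

\smallskip\noindent
{\it\textbf{(F)} $\dim B=r+n>0$, and $\fm$ lies in the $B$-span of the
monomials of positive weight.}

\smallskip\noindent
Put $\cA=B[x^{\pm1},y]$, and let $\cA_\lambda$ be the $B$-span of the
monomials of weight at least $\lambda$. On $\cA_\lambda$ we have
$v\geq\lambda$. An \textbf{$x$-monomial} is a unit of $B$ times some
$x^\gamma$.

\begin{lemma}\label{gr}
Each nonzero $f\in\cA$ lies in $\cA_\lambda$ for a largest $\lambda$, its
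weight. The associated graded ring is $\kappa[X^{\pm1},Y]$, where $X$ and
$Y$ are independent variables.
\end{lemma}

\begin{proof}
Take finitely many monomials of positive weight whose span contains $\fm$
and whose exponents generate a monoid $Q$ of rank $r+n$. Adjoin them to $B$
and localize at the center. The resulting local model $B'$ has residue
field $\kappa$, hence dimension $r+n$.

Let $I_\lambda\subseteq B'$ be generated by the monomials from $Q$ of
weight at least $\lambda$. This filtration is linearly equivalent to the
filtration by powers of the maximal ideal, and $\kappa[Q]$ maps onto its
graded ring. If this map had a kernel, then $B'/I_\lambda$ would have
length $O(\lambda^{r+n-1})$. So it is an isomorphism.

After multiplication by a monomial, any finite set of monomials can be
included in such a $Q$. This gives the second assertion, and shows that
$\bigcap\cA_\lambda=0$. For the first assertion, write $f$ as a combination
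of monomials, and repeatedly use (F) to rewrite the coefficients which lie
in $\fm$. The weights which arise form a discrete set.
\end{proof}

We write $\ini f$ for the initial form and put $k=\kappa(X)$. We are now in
the situation of Section~\ref{opt}. The initial forms of the elements whose
value exceeds their weight generate a prime ideal $\fp$ of $k[Y]$, the
\textbf{center} of the frame. The frame is \textbf{interior} if $a_j<vy_j$
for all $j$, that is, if $\fp=(Y)$.

A frame $(B',x',y',a')$ \textbf{refines} the given one if $B\subseteq B'$,
the $x_i$ are $x'$-monomials, and $\cA'$ is a localization of $\cA$ at a
set of $x'$-monomials. This relation is transitive. Each of the following
operations gives a refinement:
\begin{itemize}
\item increasing the $a_j$ within the bounds $vy_j$;
\item adjoining finitely many monomials of positive weight to $B$, and
localizing;
\item a triangular substitution in $y$ whose terms are monomials of the
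right weight with coefficients in $B$.
\end{itemize}
The remaining operation is a form of Zariski's Perron transform.

\begin{lemma}\label{perron}
a) If the center $\fp$ is not maximal, there is a refinement with smaller
$n$.

b) Suppose that $\fp$ is maximal. Let $\nu$ be a graded weighting at $\fp$
and let $0\ne f\in\cA$. Then there is an interior refinement with
$k'[Y']=\gr_\nu$ in which the initial form of $f$ is $\ini_\nu(\ini f)$.

c) Suppose that $v$ is finite on nonzero elements. Given finitely many
$x$-monomials of value $\geq0$, there is a refinement in which $B'$ is
regular with parameters $(x',y')$ and contains these elements.
\end{lemma}

\begin{proof}
Let $S=\{j\mid a_j=vy_j\}$. The group of Laurent monomials in $x$ and the
$y_j$, $j\in S$, has a basis $(x',\zeta)$ such that the $x_i'$ have
independent values and the $\zeta_i$ have value $0$. Let $B'$ be the
localization of $B[\zeta^{\pm1}]$ at the center of the valuation. Let $C$
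be the localization of the Laurent polynomial ring $\kappa[\zeta^{\pm1}]$
at the ideal of relations among the residues of the $\zeta_i$. It is
regular and maps onto $B'/\fm B'$.

Let $y'$ consist of the $y_j$ with $j\notin S$, with their old weights,
together with lifts of regular parameters of $C$, with weight $0$. Call
these weights $a'$. The number of the elements $x',y'$ is $\dim B'$. Every
old monomial is a unit times a new monomial of the same weight. So for
every positive vector $u$ and small $\tau>0$, the data
$(B',x',y',a'+\tau u)$ form an interior refinement. The number of the $y'$
is the height of $\fp$. This proves a).

b) The graded localization of $\kappa[X^{\pm1},Y]$ at $\fp$ is a
localization of $G=C[X'^{\pm1}][Y_j\mid j\notin S]$, with regular
parameters $Y'$. Let $\nu$ be given by $z$ and a decreasing $u$. Order $Y'$
so that, for each $i$, the elements $z_1,\dots,z_i,Y'_{i+1},\dots,Y'_n$ are
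regular parameters. Then
\[
Y_i'\equiv A_i(Y'_{i+1},\dots,Y'_n)
\]
modulo $z_1,\dots,z_i$ and a high power of $\fp$. Here $A_i$ is graded, has
coefficients in $C[X'^{\pm1}]$, and has no constant term. The elements
$Y_i'-A_i$ define $\nu$. We replace $y'$ by their lifts; the assertion
about $a'+\tau u$ remains true.

In $G$, write $\ini f$ as a graded combination of monomials $Y'^\beta$ with
$\beta\cdot u\geq\nu(\ini f)$ and with coefficients in $C[X'^{\pm1}]$. This
expression lifts to one for $f$, up to terms of higher weight at $\tau=0$.
For small $\tau$ we obtain the required initial form.

c) First increase $a$ to $vy$, so that $S$ contains all indices. Finitely
many non-negative elements of a finitely generated ordered abelian group
are non-negative integral combinations of a basis of positive elements
(see [Z], [KK]). So we can choose $x'$ with positive values such that the
given monomials, and finitely many monomials of positive weight whose span
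contains $\fm$, have non-negative exponents in $x'$. Adjoin $x'$ to $B'$
and localize. The maximal ideal is then generated by $x'$ and $y'$.
\end{proof}

\section{Reduction of order}

\begin{proposition}\label{order}
Take a frame with $n\leq\delta+1$, and let $0\ne f\in\cA$.

a) If $vf<\infty$, then $f$ is an $x$-monomial in some refinement.

b) Let $vf=\infty$. Suppose that there is a derivation $\partial$ of $\cA$
with $v(\partial f)<\infty$ which vanishes on a subring over which $B$ is
essentially of finite type. Then in some refinement
\[
f=x^\gamma(Uy_1+h),
\]
where $U\in B^\times$ and $h$ is a $B$-linear combination of monomials in
$x,y_2,\dots,y_n$ of weight at least $a_1$.
\end{proposition}

\begin{proof}
Pass to a refinement with least $n$. By Lemma~\ref{perron}~a), all further
centers are maximal. It suffices to find a refinement in which $\ini f$ has
order $0$ at the center in case a), and order $1$ in case b). Indeed,
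Lemma~\ref{perron}~b) then turns $\ini f$ into a single term $cX^\gamma$ or
$cX^\gamma Y_1$. We collect the terms of $f$ which are divisible by this
monomial, and adjoin the quotients of positive weight to $B$.

Suppose then that in all refinements the order is at least $1$ in case a),
and at least $2$ in case b). Consider the interior refinements in which
$\ini f$ belongs to an optimal pair. They exist by Proposition~\ref{exist}
and two applications of Lemma~\ref{perron}~b). A graded change of
coordinates of $\gr_{\nu_1}$ which is homogeneous for the type of $\nu_1$
is a product of triangular substitutions, permutations and rescalings by
$x$-monomials, so it lifts to frames. By (\ref{LP}) and Lemma~\ref{acc}, we
can choose such a refinement whose optimal pair $(\Phi,w)$ has the largest
level $s$.

We let the weights move, taking $a+\tau w$ at time $\tau\geq0$. Let $W$ be
the weight of $f$ at time $0$. A \textbf{stop} is the first time at which
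the frame is not interior or the initial form differs from $\Phi$. Up to
and including that time, $f$ has weight $W+\tau$. At the stop its initial
form $\Psi$ is the sum of $\Phi$ and terms of $w$-degree less than $1$.

Apply Proposition~\ref{exist} to $\Psi$ and the center at the stop. By
Lemma~\ref{perron}~b) and the maximality of $s$, the weightings it provides
satisfy $\|u\|\leq s+\varepsilon$. So Proposition~\ref{rigid} applies. It
gives graded lowering coordinates which generate the center and turn $\Psi$
into $\Phi$. If $\Psi$ were equal to $\Phi$, then these coordinates would
be $Y$ and the frame would be interior. Hence $\Psi\neq\Phi$.

Lift these coordinates to a substitution in $y$. The frame is now interior
again, with initial form $\Phi$. At time $0$, each new term
$x^\gamma y^\beta$ in $y_j$ has weight
\begin{equation}\label{excess}
a_j+\tau(w_j-\beta\cdot w)>a_j .
\end{equation}
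So the filtration at time $0$ and the initial form at time $0$ are
unchanged. We continue in the same way, keeping $B$, $x$ and $w$.

{\em The stops do not accumulate.} Let $\Gamma\subset\R$ be the group
generated by the $vx_i$ and the $a_j$. Choose a finitely generated monoid
$M\subset\Gamma_{\geq0}$ with the following two properties at time $0$. The
ideal $\fm$ lies in the span of monomials with weights in $M\setminus\{0\}$,
and $f$ lies in the span of monomials with weights in $W+M$. By Gordan's
lemma we may assume that $M$ is saturated in $\Gamma$.

Rewriting coefficients by (F) preserves these properties. Since
$\Psi\ne\Phi$ at a stop $\tau$, we get $\tau(1-\beta\cdot w)\in M$ for some
$\beta$ with $\beta\cdot w<1$. Hence $N\tau\in M$ for an integer $N\geq1$
which depends only on $w$. The excess $\tau(w_j-\beta\cdot w)$ in
(\ref{excess}) lies in $\Gamma$ and is a positive rational multiple of
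$\tau$. So it lies in $M$. Thus the substitution also preserves both
properties, and all stops lie in the discrete set $N^{-1}M$.

{\em The time is bounded.} In case a) we have $W+\tau\leq vf$. In case b)
the derivation extends to every refinement, and at time $0$ it lowers
weights by at most some constant $c$. In the current coordinates, $f$ is a
$B$-linear combination of monomials of weight at least $W+\tau$ at time
$\tau$. Weights do not decrease with time. So the Leibniz rule gives
\[
v(\partial f)\geq W+\tau-\tau w_1-c .
\]
As $\Phi$ has order at least $2$, (\ref{LP}) yields
$\alpha_1w_1\leq s\leq|\alpha|/2$. Hence $w_1<5/8$, and $\tau$ is bounded.

These two assertions contradict each other.
\end{proof}

\section{The general case}

We first treat places of rank one. For the induction on the rank we need
some control of denominators.

\begin{proposition}\label{rankone}
Let $P$ be a place of rank one of $F|K$. Suppose that $R=K$ has
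characteristic $p$, and that $P$ is $K$-trivial of transcendence defect at
most $\delta$; or suppose that we are in the situation of
Theorem~\ref{MT2}. Let $C\subset\cO_P$ be a finitely generated $R$-algebra
with field of fractions $F$, and let $Z\subset\cO_P\setminus\{0\}$ be
finite. Then there is a regular local model which is a localization of
$C[c_1/c,\dots,c_l/c]$, with $c,c_i\in C$, in which $c$ and the elements of
$Z$ are units times monomials in a regular parameter system.
\end{proposition}

\begin{proof}
We first show that $F$ has a frame with $n\leq\delta$. Choose a
transcendence basis of $F|K$ which consists of lifts of a transcendence
basis of $FP|KP$, and of elements of positive value whose values span
$(v_PF/v_PK)\otimes\Q$. Let $F_0$ be the field it generates over $K$. The
localized polynomial ring over $R$ in this basis is a regular local model
of $F_0$. Among its obvious parameters, let $x$ be a maximal family with
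independent values and let $y$ be the rest. With $a=v_Py$, this is a frame
with $n\leq\delta$.

The extension $F|F_0$ is a tower of simple extensions, each separable or
purely inseparable of degree $p$. Let $F_2=F_1(\vartheta)$ be one of them,
with $v_P\vartheta>0$, and suppose that $F_1$ has a frame with
$n\leq\delta$. Let $f\in\cA[T]$ be a nonzero scalar multiple of the minimal
polynomial of $\vartheta$. Equip $F_1(T)$ with the composite of the
$f$-adic valuation and $v_P$. Adding $T$ to $y$, with weight
$v_P\vartheta$, gives a frame on $B[T]_{(\fm,T)}$ with $n\leq\delta+1$. In
it, $vf=\infty$.

In the separable case let $\partial=\partial/\partial T$. In the other case
$R=K$, and $\vartheta^p\notin F_1^p$. Then $\vartheta^p\notin K'F_1^p$ for
some field $K'$ with $K^p\subseteq K'\subseteq K$ and $[K:K']<\infty$; see
[Ma, \S30]. Choose a $K'$-derivation $\partial$ of $F_1$ which does not
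vanish on $\vartheta^p$. Scale it so that it preserves $\cA$, and put
$\partial T=0$. In both cases $v(\partial f)<\infty$.

Apply Proposition~\ref{order}~b) and pass to the residue field $F_2$ of the
$f$-adic valuation. There we have $y_1=-U^{-1}h$. The image of $B$ is a
local model of $F_2$ whose dimension is smaller by one. Together with the
images of $x,y_2,\dots,y_n$ it satisfies (F). So $F_2$, and by induction
$F$, has a frame with $n\leq\delta$.

By Proposition~\ref{order}~a) and Lemma~\ref{perron}~c), there is a frame
whose ring $B_1$ is regular with parameters $x,y$ and contains $C$. Write
$B_1$ as a localization of $C[c_1/c,\dots,c_l/c]$. In the same way, refine
to a frame with a regular ring $B_2$ in which $c$ and the elements of $Z$
are $x$-monomials lying in $B_2$.

Let $S\subset C$ be the set of elements which are $x$-monomials in this
last frame. Every $x$-monomial which lies in $S^{-1}C$ is invertible there.
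Hence $S^{-1}C$ contains $B_1$, then $\cA_1$, and then $\cA_2\supseteq B_2$.
So finitely many generators of $B_2$ have a common denominator in $S$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{MT} and~\ref{MT2}]
The case $\delta=0$ of Theorem~\ref{MT} is contained in [KK] and [C]. Fix
$\delta\geq1$. We prove uniformizability with monomialization for all
places of transcendence defect at most $\delta$, by induction on the rank.
Rank zero is trivial, and rank one is Proposition~\ref{rankone}. In higher
rank $R$ is a field or a discrete valuation ring.

Write $P$ as the composite of a place $P_1$ and a place $\bar P$ of rank
one of $FP_1$. Their transcendence defects add up to that of $P$. There is
a regular local model $B_1$ for $P_1$ in which the elements of $Z$ are
units times monomials in parameters $z_1,\dots,z_m$. This follows from the
induction hypothesis, or from [H1] if $P_1$ has residue characteristic $0$.
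We may assume that $FP_1$ is algebraic over the residue field of $B_1$.

An element of $B_1$ outside $\cO_P$ is a unit of $B_1$, and its inverse
lies in $\cO_P$. Hence $B_1=C_\fp$ for a finitely generated $R$-algebra
$C\subset\cO_P$ which contains $z$. Choose a finite set
$S\subset C\setminus\fp$ which contains numerators and denominators of the
units occurring in the elements of $Z$. Let it also contain an element $d$
with $d\fp\subseteq(z)C$.

Apply Proposition~\ref{rankone} to $C/\fp$, the place $\bar P$ and the
image of $S$. We get a regular local ring $\bar B$. Lift the elements
$c,c_i$ to $C$, and put
\[
C'=C[c_1/c,\dots,c_l/c]\subset\cO_P,\qquad\fp'=\fp B_1\cap C'.
\]
Then $\bar B$ is a localization of $C'/\fp'$. Choose $s_1,\dots,s_j\in C'$
which lift its regular parameters up to units. For large $N$ we have
$(cd)^N\fp'\subseteq(z)C'$. Put $z'=z/(cd\,s_1\cdots s_j)^N$, and let $B$
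be the localization of $C'[z']$ at the center of $P$. Then
\[
\fp'B\subseteq(s_1\cdots s_j)^N(z')B,\qquad B/(z')=\bar B .
\]
Since $\dim B\geq m+j$, the ring $B$ is regular with parameters $(z',s)$.

Modulo $\fp'B$, the element $c$ and the elements of $S$ are units times
monomials in $s$. If $N$ is at least as large as all the exponents
involved, the displayed inclusion shows that they have the same form in
$B$. So the $z_i$, and hence the elements of $Z$, are units times Laurent
monomials in $(z',s)$. We may assume from the start that $Z\subset C$. Then
$Z\subset B$, and the exponents are non-negative. This completes the
induction.

In Theorem~\ref{MT}, add lifts of a transcendence basis of $FP|K$ to $Z$.
The dimension formula then gives the stated dimension. If $FP|K$ is
separable, the residue field of $B$ is separable over $K$. A regular local
model with this property is smooth over $K$.
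\end{proof}

\begin{thebibliography}{KK2}
\bibitem[A]{A} Abhyankar, S.: {\it Local uniformization on algebraic
surfaces over ground fields of characteristic $p\ne0$}, Ann.\ Math.\
{\bf 63} (1956), 491--526
\bibitem[ATW]{ATW} Abramovich, D. -- Temkin, M. -- W{\l}odarczyk, J.:
{\it Functorial embedded resolution via weighted blowings up}, Algebra
Number Theory {\bf 18} (2024)
\bibitem[Ax]{Ax} Ax, J.: {\it Zeros of polynomials over local fields --
the Galois action}, J.\ Algebra {\bf 15} (1970), 417--428
\bibitem[Bu]{Bu} Burnol, J.-F.: {\it Remarques sur la stabilit\'e en
arithm\'etique}, Internat.\ Math.\ Res.\ Notices (1992), 117--127
\bibitem[C]{C} Cutkosky, S.~D.: {\it Local uniformization of Abhyankar
valuations}, Michigan Math.\ J.\ {\bf 71} (2022), 859--891
\bibitem[CP]{CP} Cossart, V. -- Piltant, O.: {\it Resolution of
singularities of arithmetical threefolds}, J.\ Algebra {\bf 529} (2019),
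268--535
\bibitem[H1]{H1} Hironaka, H.: {\it Resolution of singularities of an
algebraic variety over a field of characteristic zero I, II}, Ann.\ Math.\
{\bf 79} (1964), 109--326
\bibitem[H2]{H2} Hironaka, H.: {\it Characteristic polyhedra of
singularities}, J.\ Math.\ Kyoto Univ.\ {\bf 7} (1967), 251--293
\bibitem[HW]{HW} Hara, N. -- Watanabe, K.-i.: {\it F-regular and F-pure
rings vs.\ log terminal and log canonical singularities}, J.\ Algebraic
Geom.\ {\bf 11} (2002), 363--392
\bibitem[Ke]{Ke} Kempf, G.: {\it Instability in invariant theory}, Ann.\
Math.\ {\bf 108} (1978), 299--316
\bibitem[KK]{KK} Knaf, H. -- Kuhlmann, F.-V.: {\it Abhyankar places admit
local uniformization in any characteristic}, Ann.\ Sci.\ \'Ecole Norm.\
Sup.\ {\bf 38} (2005), 833--846
\bibitem[KK2]{KK2} Knaf, H. -- Kuhlmann, F.-V.: {\it Every place admits
local uniformization in a finite extension of the function field}, Adv.\
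Math.\ {\bf 221} (2009), 428--453
\bibitem[Ma]{Ma} Matsumura, H.: {\it Commutative ring theory}, Cambridge
University Press (1986)
\bibitem[Mc]{Mc} McQuillan, M.: {\it Very functorial, very fast, and very
easy resolution of singularities}, Geom.\ Funct.\ Anal.\ {\bf 30} (2020),
858--909
\bibitem[MFK]{MFK} Mumford, D. -- Fogarty, J. -- Kirwan, F.: {\it Geometric
invariant theory}, 3rd edition, Springer (1994)
\bibitem[Mo]{Mo} Moh, T.~T.: {\it On a stability theorem for local
uniformization in characteristic $p$}, Publ.\ RIMS {\bf 23} (1987),
965--973
\bibitem[NS]{NS} Novacoski, J. -- Spivakovsky, M.: {\it Reduction of local
uniformization to the rank one case}, in: Valuation Theory in Interaction,
EMS (2014); arXiv:1204.4751
\bibitem[T]{T} Temkin, M.: {\it Inseparable local uniformization}, J.\
Algebra {\bf 373} (2013), 65--119
\bibitem[T2]{T2} Temkin, M.: {\it Height reduction for local uniformization
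of varieties and non-archimedean spaces}, arXiv:2301.09160
\bibitem[Te]{Te} Teissier, B.: {\it Overweight deformations of affine toric
varieties and local uniformization}, in: Valuation Theory in Interaction,
EMS (2014); arXiv:1401.5204
\bibitem[Z]{Z} Zariski, O.: {\it Local uniformization on algebraic
varieties}, Ann.\ Math.\ {\bf 41} (1940), 852--896
\end{thebibliography}
\end{document}
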